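\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainthm}{Theorem 1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On Dense Ruzsa--Szemer\'edi Graphs with Linear-Size Induced Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$-vertex graphs whose edges can be partitioned into $t$ induced matchings of size $\Omega(n)$. The best known construction is that of Fischer et al.\ [STOC'02], with $t=n^{\Omega(1/\log\log n)}$, and it has been open whether $t$ can be polynomial in $n$.

We answer this question with an exponent arbitrarily close to the optimal value $1$. For every $\eta>0$, there is a constant $c>0$ such that, for all large $n$, some $n$-vertex bipartite graph decomposes into $n^{1-\eta}$ induced matchings of size $cn$. The construction is recursive, and all levels of the recursion share the same bits of a vertex's name.

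As a consequence, for every $\eta>0$, there is a constant $\epsilon>0$ such that one-pass streaming algorithms for $(1-\epsilon)$-approximate bipartite matching need $\Omega(n^{2-\eta})$ bits of space. The previous bound for constant $\epsilon$ was $n^{1+\Omega(1/\log\log n)}$.
\end{abstract}

\section{Introduction}

An \emph{$(r,t)$-Ruzsa--Szemer\'edi graph} (RS graph) is a graph whose edge set is the disjoint union of $t$ induced matchings, each of size $r$. Ruzsa and Szemer\'edi \cite{RS78} showed that $r$ and $t$ cannot both be linear in the number $n$ of vertices. Using Behrend's construction \cite{Beh46}, they also showed that both can be $n^{1-o(1)}$.

Many applications in property testing, streaming and dynamic algorithms need matchings of \emph{linear} size, that is, $r=cn$ for a constant $c>0$. In this regime, Fischer et al.\ \cite{FLN02} achieved $t=n^{\Omega(1/\log\log n)}$, and Goel et al.\ \cite{GKK12} obtained the same bound for every $c<\frac14$ (see Table~\ref{tab}). The known upper bounds for $c<\frac14$ are all of the form $n^{1-o(1)}$ \cite{Fox11,FHS17}. Whether $t=n^{\Omega(1)}$ is possible is a well-known open problem \cite[Section 6.2]{CF13}, and the gap is still recorded as open in recent work \cite{LNNS26}.

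\begin{table}[ht]
\centering
\begin{tabular}{|lll|}
\hline
Matching size $r$ & Number of matchings $t$ & Reference\\
\hline
$n/e^{O(\sqrt{\log n})}$ & $n/3$ & Ruzsa and Szemer\'edi \cite{RS78}\\
$n^{1-o(1)}$ & $(1-o(1))\binom n2/r$ & Alon et al.\ \cite{AMS13}\\
$(\frac16-o(1))n$ & $n^{\Omega(1/\log\log n)}$ & Fischer et al.\ \cite{FLN02}\\
$(\frac14-\epsilon)n$ & $n^{\Omega_\epsilon(1/\log\log n)}$ & Goel et al.\ \cite{GKK12}\\
$\Omega_\eta(n)$ & $n^{1-\eta}$ & Theorem~\ref{thm:main}\\
\hline
\end{tabular}
\caption{Constructions of $n$-vertex RS graphs.\label{tab}}
\end{table}

\subparagraph*{Our Results.}
Our main result settles this problem.

\begin{theorem}[simplified]\label{thm:main}
For every constant $\eta>0$, there are bipartite $n$-vertex RS graphs with $n^{1-\eta}$ induced matchings of size $\Omega(n)$.
\end{theorem}

Letting $\eta$ tend to $0$ slowly, we obtain $n^{1-o(1)}$ induced matchings of size $r(n)$ for \emph{every} function $r(n)=o(n)$. The reduction of Goel et al.\ \cite{GKK12} turns Theorem~\ref{thm:main} into a nearly quadratic space lower bound.

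\begin{theorem}\label{thm:stream}
For every $\eta>0$, there is an $\epsilon>0$ such that every one-pass streaming algorithm that outputs a $(1-\epsilon)$-approximate maximum matching of an $n$-vertex bipartite graph with probability at least $\frac23$ uses $\Omega(n^{2-\eta})$ bits of space.
\end{theorem}

\subparagraph*{Techniques.}
As in \cite{FLN02}, a vertex is essentially a vector of counters. Each matching is indexed by a message $X$, its edges add an encoding of $X$ to the counters, and its endpoints are recognised by inner products. For the shift to go unnoticed, each counter needs a range that is polynomial in the length of $X$. This causes the factor $\log\log n$ in \cite{FLN02}. We avoid it in three steps.
\begin{enumerate}
\item \textbf{Stacking.} We cut $X$ into digits that share their counters. To separate $X$ from another message $Y$, only their first differing digit matters, and the effect of all earlier digits can be computed from $Y$.
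\item \textbf{Sampling.} Shifting only a sparse random sample of the counters requires a much smaller range. However, some messages $Y$ agree with $X$ on the sample. A \emph{sampler} excludes all such $Y$ by tests that any fixed message passes at almost all vertices. We build samplers recursively from stacks, and the counters of a stack overwrite memory that the deeper levels have already used.
\item \textbf{Restoring the distance.} Encodings of rate close to $1$ have small distance, so each level could lose a constant factor. We prevent this by using the stack only to find a small part of the message on which $X$ and $Y$ differ \emph{somewhere}. A product code turns this back into a constant relative distance.
\end{enumerate}
Several ingredients are classical. We encode with vectors of equal length as in \cite{Beh46}; see \cite{AMS13} for a related use of Euclidean geometry in RS graphs. Stacking is a form of superposition coding with successive cancellation \cite{Cov72}. The reuse of occupied memory is similar in spirit to catalytic computation \cite{BCK14}. Lemma~\ref{lem:hide} is an instance of the standard second-moment method for mixtures.

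\subparagraph*{Discussion.}
The multi-pass streaming lower bounds of Assadi \cite{A22} and of Assadi and Sundaresan \cite{AS23} apply to constant approximation factors under the hypothesis that $t=n^{\Omega(1)}$ is possible. Theorem~\ref{thm:main} proves this hypothesis. Liu et al.\ \cite{LNNS26} recently dispensed with it for algorithms that output a matching, whereas \cite{AS23} also covers size estimation.

The dynamic matching algorithms of \cite{BG24,AKK25} are fast if \emph{ordered} RS graphs with matchings of size $cn$ are sparse, for a constant $c$ that depends on the accuracy. Every RS graph is an ordered RS graph, so such graphs have $n^{1-\eta}$ matchings once $c$ is small enough.

\subparagraph*{Further Related Work.}
Fox et al.\ \cite{FHS17} showed that $t$ is bounded for $c>\frac14$ and that $t=O(n/\log n)$ for $c>\frac15$. Jin et al.\ \cite{JXLX26} proved the sharp bound $t\le 2\log n+2$ for $c=\frac14$. Pratt \cite{Pra25} showed that ordered and unordered RS graphs have essentially the same exponent. Yoshida \cite{Yos26} used a variant of RS graphs based on positive matchings to prove lower bounds for monotonicity testing.

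\subparagraph*{Outline.}
Section~\ref{sec:prelim} fixes parameters and encodings. Section~\ref{sec:reg} analyses the counters, and Section~\ref{sec:samp} constructs samplers. We prove Theorems~\ref{thm:main} and~\ref{thm:stream} in Section~\ref{sec:graph} and list open problems in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, $\|\cdot\|$ is the Euclidean norm, and the distance between two distributions is their total variation distance. We use Hoeffding's inequality in the following form: if the $z_i\in[-1,1]$ are independent and have mean zero, then $\Pr[|\ip z\xi|>\lambda]\le 2\exp(-\lambda^2/(2\|\xi\|^2))$.

For $L$ dividing $G$, a \emph{$(G,L)$-pick} is the following random vector in $\{0,L\}^G$. Cut $[G]$ into \emph{buckets} of $L$ consecutive indices, and independently in each bucket give the value $L$ to one uniformly chosen index. Every entry has expectation $1$.

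\subparagraph*{Parameters.}
Let $\delta\le\frac1{32}$ be a power of two. Put $B=300000$ and $K_{\min}=2^{C_0/\delta}$, where $C_0$ is a sufficiently large absolute integer constant. Let $F$ be a power of two that is sufficiently large in terms of $\delta$, let $\FF$ be the field with $F$ elements, and let $k=(1-\delta)F$. We use the largeness of $C_0$ and $F$ without comment, and we make no attempt to optimise exponents.

A pair $(w,K)$ is \emph{admissible} if $K$ is a power of two with $K_{\min}\le K\le F^{1/B}$, and $w\le F^{11}$ is a positive multiple of $F^9/K$. We then write $m=F^2w\log F$, and $\mu$ denotes the largest power of two with $\mu\le\sqrt m$. Note that
\[
F^5\le\mu\le F^7\qquad\text{and}\qquad \mu^2\le m\le4\mu^2 .
\]

\subparagraph*{Messages.}
A \emph{message of width $w$} is an array $X\in\FF^{k\times k\times w}$, and we call $m$ its \emph{size}. Let $\Gamma\in\FF^{F\times k}$ generate a Reed--Solomon code. For $a\in[F]$, define
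\[
\text{\emph{row} $a$ of $X$}=\sum_{i}\Gamma(a,i)X(i,\cdot,\cdot),\qquad
\text{\emph{column} $a$ of $X$}=\sum_{i}\Gamma(a,i)X(\cdot,i,\cdot).
\]
Distinct messages differ in at least $\delta F$ rows. A row consists of at most $m/F$ bits.

\subparagraph*{Encodings.}
An \emph{encoding} $\theta$ maps each possible row to a string of $\ell$ vectors in $\Z^D$, where $F^7$ divides $\ell$ and all vectors used have the same norm. Applying it to every row of $X$ gives a string $\theta(X)$ with $d=F\ell$ \emph{positions}. For two messages $X,Y$ and a position $l$, let
\[
\gap_l=\tfrac12\|\theta(X)_l-\theta(Y)_l\|^2=\ip{\theta(X)_l}{\theta(X)_l-\theta(Y)_l}.
\]
The encoding has \emph{margin} $\gamma$ if the average gap within a row is at least $\gamma$ whenever $X$ and $Y$ differ in that row. It is \emph{$K$-bounded} if $D$ and the absolute values of all entries are at most $K^{0.1}$, and if $d\ge m/K$, $dD\le K^{0.1}m$ and $\gamma\ge1/K$.

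\begin{lemma}\label{lem:enc}
Let $K_{\min}\le K\le F$, $b=\lfloor0.1\log K\rfloor$ and $q=2^b$. For every width divisible by $F^8$, with corresponding size $m$, there are
\begin{enumerate}
\item a \emph{compact} encoding with $D=1/\delta$, entries in $\{0,\dots,q-1\}$, margin $\delta/2$, and $m\le dDb\le(1+6\delta)m$;
\item a \emph{balanced} encoding with $D=1$, entries $\pm1$ and $d=4q^2m$, for which the average gap of any two distinct rows lies in $[1-\frac1q,1+\frac1q]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Some set $\Sigma\subseteq\{0,\dots,q-1\}^D$ of vectors of equal norm has size at least $q^{D-2}/D\ge2^{(1-3\delta)Db}$. Let $\ell$ be the least multiple of $F^7$ with $\ell Db\ge(1+5\delta)m/F$. The Gilbert--Varshamov argument gives a code in $\Sigma^\ell$ of Hamming distance at least $\delta\ell$ and size at least $|\Sigma|^{(1-\delta)\ell}2^{-\ell}\ge2^{(1-4\delta)\ell Db}\ge2^{m/F}$. Distinct symbols have gap at least $\frac12$, which proves the first part.

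For the second part, give each row a uniformly random string of $\ell=4q^2m/F$ signs. By Hoeffding's inequality, a fixed pair of rows fails with probability at most $2e^{-2m/F}$. There are fewer than $\frac12 2^{2m/F}$ pairs.
\end{proof}

\section{Registers}\label{sec:reg}

Fix an admissible pair $(w,K)$. A \emph{register} of \emph{order} $N\ge K$ and \emph{modulus} $P$ is a set of at least $F$ and at most $Km$ coordinates. Each coordinate holds a \emph{phase} $(x+\frac12)/P\in\mathbb R/\Z$, where $x$ is an integer. Phases are cyclic, so we use one further bit per coordinate to read them as real numbers.

\subparagraph*{Lifts.}
A \emph{lift} of a phase is one of its two representatives in $(-1,1)$. Call $\varepsilon=N^{-10}$ the \emph{floor} of the register, and let
\[
f(z)=\tfrac12\big(1+(1-\varepsilon)\cos\pi z\big),\qquad\text{so that}\quad f(z)+f(z+1)=1 .
\]
Given a phase vector and a real vector $\Delta$, the distribution $\mathcal L_\Delta$ independently chooses the lift $z_i$ of each coordinate $i$ with probability $f(z_i-\Delta_i)$. A sample from $\mathcal L_0$ is a \emph{standard lift}. We use the same notation for several registers at once.

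Along an edge of our graph, a register has initial phases $\alpha$, final phases $\alpha'$, and a \emph{shift} $\Delta$. A shift will always have entries in $\frac1P\Z$ and satisfy $\|\Delta\|_\infty\le N^{-5}$. Coordinate $i$ is \emph{damaged} if $\alpha'_i\ne\alpha_i+\Delta_i$.

A lift $z'$ of $\alpha'$ \emph{follows} a lift $z$ of $\alpha$ if $z_i'\equiv z_i+\Delta_i\pmod 2$ for all undamaged $i$. Suppose that $z$ is standard and that the damaged coordinates of $z'$ are drawn as in $\mathcal L_\Delta$. Since $f$ has period $2$, the whole of $z'$ then has distribution $\mathcal L_\Delta$.

Coordinate $i$ \emph{overflows} if $z_i+\Delta_i\notin(-1,1)$. The register is \emph{tame} if at most $N^3\mu$ coordinates overflow. A vector $\xi$ with $\|\xi\|_\infty\le K$ is \emph{typical} for $z$ if $|\ip z\xi|\le N^3\mu$.

\begin{lemma}\label{lem:typ}
Let $z$ be a standard lift of a uniformly random phase vector. A fixed $\xi$ with $\|\xi\|_\infty\le K$ is typical except with probability $2^{-N^2}$. For a fixed shift $\Delta$, the expected number of overflows is at most $3N^{-10}\|\Delta\|_1$.
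\end{lemma}
\begin{proof}
The $z_i$ are independent and symmetric, and $\|\xi\|^2\le4K^3\mu^2$. So Hoeffding's inequality bounds the failure probability by $2e^{-N^3/8}$.

Exactly $P|\Delta_i|$ values of $z_i$ overflow. Each lies within $N^{-5}$ of $\pm1$, and hence has probability $f(z_i)/P\le(\frac12+\frac{\pi^2}4)N^{-10}/P\le3N^{-10}/P$.
\end{proof}

If $z'$ follows $z$ with $o$ overflows and $g$ damaged coordinates, then $\|z'-z-\Delta\|_1\le2o+3g$. Hence, for $\|\xi\|_\infty,\|\xi'\|_\infty\le K$,
\begin{equation}\label{eq:follow}
|\ip{\Delta}{\xi-\xi'}|\le|\ip{z}{\xi-\xi'}|+|\ip{z'}{\xi-\xi'}|+2K(2o+3g).
\end{equation}

\subparagraph*{Links.}
Let $\Theta$ be a string of $d_0$ vectors, each of dimension at most $Km/d_0$ and with entries in $[-K,K]$. Let $\tau$ and $\tau'$ be nonnegative weights on its positions, each of average $1$. A \emph{link of order $N$ from $\tau$ to $\tau'$ carrying $\Theta$} is a register of order $N$ with shift
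\[
\Delta_l=s(\tau_l-\tau'_l)\Theta_l,\qquad\text{where } s=N^8/\mu .
\]
Positions at which both weights vanish may be omitted. We have $\|\Delta\|_1\le2sK^2m\le8N^{10}\mu$. In the setting of Lemma~\ref{lem:typ}, Markov's inequality therefore shows that a link is tame except with probability $24/N^3$.

\begin{lemma}\label{lem:link}
Consider a tame link with at most $K\sqrt m$ damaged coordinates, and let $z'$ follow $z$. If $\xi$ and $\xi'$ are both typical for both $z$ and $z'$, then $|\ip\Delta{\xi-\xi'}|\le sm/N^3$.
\end{lemma}
\begin{proof}
Inequality~\eqref{eq:follow} gives the bound $4N^3\mu+2K(2N^3+6K)\mu\le5N^4\mu\le sm/N^3$.
\end{proof}

\subparagraph*{Hiding.}
For a random vector $\Delta$ and a fixed vector $\bar\Delta$, we write $\Delta\approx_\zeta\bar\Delta$ if the mixture $\E\,\mathcal L_{c+\Delta}$ is within distance $\zeta$ of $\mathcal L_{c+\bar\Delta}$, for all phases and all fixed vectors $c$.

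Suppose that $\Delta$ depends on several independent groups of coins. Since $c$ is arbitrary, we may average over one group at a time while the others are fixed, and the errors add up. The next lemma handles one such step. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:hide}
Let $y_1,\dots,y_G$ be vectors with disjoint supports, on registers of floor at least $\varepsilon$. Suppose that $\|y_g\|^2\le a/G$ for all $g$, where $a\ge1$. If $\sigma$ is a $(G,L)$-pick, then
\[
\sum_g(\sigma_g-1)y_g\approx_{100\zeta}0,\qquad\text{where }\zeta=\frac{aL}{\varepsilon\sqrt G}.
\]
\end{lemma}

\section{Samplers}\label{sec:samp}

\subsection{Definition}

Let $(w,K)$ be admissible. A \emph{device} for messages of width $w$ consists of the following.
\begin{itemize}
\item A \emph{memory}, made up of a \emph{tape} of $(1+8\delta)m$ bits and some \emph{scratch} bits.
\item A uniformly random string $\rho$ of \emph{coins}.
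\item For every message $X$ and every $\rho$, a permutation $\pi_{X,\rho}$ of the set of memory states.
\item Registers with initial phases $\alpha(\omega,\rho,X)$, shifts $\Delta(\rho,X)$ and final phases $\alpha'(\omega')$, where $\omega$ and $\omega'$ are memory states. The final phases depend on neither $X$ nor $\rho$.
\item A \emph{left test}, which is a predicate of a message, the coins and a lift, and a \emph{right test}, which is a predicate of a message and a lift.
\end{itemize}
A register inherited from a smaller device keeps the parameters $K$ and $\mu$ of that device. The \emph{overhead} of a device is its number of scratch bits and coins, plus twice its number of register coordinates.

A \emph{run} of $X$ is a tuple $(\omega,\rho,z,\omega',z')$ such that:
\begin{itemize}
\item $\omega'$ arises from $\pi_{X,\rho}(\omega)$ by \emph{tampering} with at most $K\sqrt m$ bits, all on the tape;
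\item $z$ is a lift of $\alpha(\omega,\rho,X)$, and $z'$ is a lift of $\alpha'(\omega')$ that follows $z$;
\item all registers are tame.
\end{itemize}
The run \emph{accepts} a message $Y$ if $Y$ passes the right test with $z'$, and passes the left test with $\rho$ and some lift of $\alpha(\omega,\rho,Y)$. This lift must equal $z$ on every register where $X$ and $Y$ have the same initial phases.

\begin{definition}
Let $\theta$ be a $K$-bounded encoding with $d$ positions and margin $\gamma$. A \emph{$(w,K,\theta)$-sampler} is a device whose coins are divided into public and private ones. The public coins determine an \emph{output} $\tau\in\{0,\mu K^{1-B}\}^d$ of average $1$, and the following hold.
\begin{description}
\item[(Size)] The overhead is at most $5000m/\log K$.
\item[(Completeness)] Fix $X$. For uniform $\omega,\rho$ and a standard lift of $\alpha(\omega,\rho,X)$, all registers are tame and $X$ passes the left test, except with probability $1/K$. For uniform $\omega'$ and a standard lift of $\alpha'(\omega')$, $X$ passes the right test except with probability $2^{-K}$.
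\item[(Hiding)] Take at most $K$ copies with arbitrary messages, common public coins and independent private coins, and let $\Delta$ be their joint shift. Let $y_1,\dots,y_d$ (the \emph{load}) have disjoint supports on further registers of floor at least $1/K$, with $\|y_l\|^2\le K/d$. Then $\Delta+\sum_l(\tau_l-1)y_l\approx_{1/K}0$.
\item[(Soundness)] If a run of $X$ accepts both $X$ and $Y\ne X$, then $\frac1d\sum_l\tau_l\,\gap_l\ge(\delta-K^{-0.05})\gamma$.
\end{description}
\end{definition}

\begin{lemma}\label{lem:sampler}
A $(w,K,\theta)$-sampler exists for every admissible $(w,K)$ and every $K$-bounded $\theta$.
\end{lemma}

We prove Lemma~\ref{lem:sampler} by downward induction on $K$. Let $\Lambda$ be the largest power of two with $\Lambda\le0.001\log K$, and define
\[
K_\Lambda=2^{\lceil K^{0.01}\rceil},\qquad K_{e-1}=K_e^{2^{19}}\quad(2\le e\le\Lambda).
\]
Then $\log K_1\le K^{0.03}$. We call $K$ \emph{terminal} if $K\ge\log^{10}F$.

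If $K$ is not terminal, then $K_1\le F^{1/B}$. So the pairs $(w/K,K_e)$ and $(2w/K,K_e)$ are admissible, and the induction hypothesis applies to them. The encodings of Lemma~\ref{lem:enc}, which we always take with parameter $K$, are $K_e$-bounded. In this case we set $P=K_1^B$.

If $K$ is terminal, we set $P=\mu$ and replace every recursive call below by the \emph{trivial sampler}. It consists of a tape that it leaves unchanged, has no coins, registers or tests, and outputs $\tau\equiv1$. It satisfies the four properties under any amount of tampering, because distinct messages differ in $\delta F$ rows.

In both cases, $\log P\le K^{0.2}$.

\subsection{The Stack}

Cut $X$ along its third index into $K$ arrays of width $w/K$, and exchange the first two indices in each. We call the resulting messages the \emph{digits} of $X$. Row $a$ of a digit is then a part of column $a$ of $X$. Digits have size $m'=m/K$. Let $\theta'$ be the compact encoding for digits, with $d'$ positions of dimension $D'=1/\delta$.

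The \emph{stack} is the device in Figure~\ref{fig:stack}. It depends on a scale $s$ and on weights $\tau^\circ$ on the $d'$ positions. We use it in two modes:
\begin{description}
\item[Inner mode:] $s=K^8/\mu$, and $\tau^\circ\in\{0,\mu K^{-2999}\}^{d'}$ has average $1$ and is determined by additional coins.
\item[Outer mode:] $s=K^{-8}/\mu$ and $\tau^\circ=0$. This mode is only used for non-terminal $K$.
\end{description}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
Let $R=K/\Lambda$ and $Q=8q$. Group the digits into $\Lambda$ \emph{epochs} of $R$ consecutive digits.
\begin{enumerate}
\item Apply a $(w/K,K_e,\theta')$-sampler to each digit of each epoch $e$. The samplers of epoch $e$ share their public coins, and hence their output $\tau^e$. All other coins are independent. The $K$ tapes together form the tape of the stack.
\item Each epoch has one \emph{cell} in $\Z_{PQ^{R-1}}$ for each of the $d'D'$ coordinates of $\theta'$. The cells of epoch $1$ are scratch. The cells of epoch $e\ge2$ are bits of the tapes of epoch $e-1$.
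\item Let $x$ be the content of the cells of epoch $e$ after Step 1, and let $\theta'_1,\dots,\theta'_R$ be the encoded digits of this epoch. Put $\beta_l=Ps(\tau^e_l-\tau^\circ_l)$ and
\[
x^{(j)}_l=x_l+\beta_l\sum_{i\le j}Q^{R-i}(\theta'_i)_l .
\]
Replace $x$ by $x^{(R)}$. Do this for every epoch.
\item The $j$th digit of the epoch has a \emph{digit register} of order $K$ and modulus $PQ^{R-j}$. Its initial phases are $(x^{(j-1)}+\frac12)/(PQ^{R-j})$. Its final phases are given by the same formula, applied to the content of the cells in $\omega'$.
\item A message passes the left (right) test if each of its digits passes the left (right) test of its sampler, and each encoded digit is typical for the lift of its digit register.
\end{enumerate}
\end{minipage}}
\caption{The stack.\label{fig:stack}}
\end{figure}

The stack is well defined. The cells of an epoch fit into the tapes of the previous epoch, since they occupy at most
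\[
d'D'(\log P+R(b+3))\le(1+\delta)Rd'D'b\le(1+8\delta)Rm'
\]
bits. The nonzero values of $s\tau^e$ and $s\tau^\circ$ are powers of two between $1/P$ and $K^{-6}$, so $\beta$ is integral. For fixed $X$ and $\rho$, Steps 1 and 3 are permutations. In particular, a uniform $\omega$ gives uniform initial phases in every digit register.

The shift of the $j$th digit register of epoch $e$ is
\begin{equation}\label{eq:stack}
\Delta_l=s(\tau^e_l-\tau^\circ_l)(\Theta_j)_l,\qquad\text{where }\Theta_j=\sum_{i\ge j}Q^{j-i}\theta'_i .
\end{equation}
Each tampered bit damages at most one of its coordinates, and no other coordinate is damaged. In inner mode, a digit register is a link of order $K$.

\begin{lemma}\label{lem:stack}
Suppose that a run of $X$ on the stack accepts $X$ and $Y\neq X$. Let $\xi$ and $\xi'$ be the encodings of their first differing digits. Then $X$ and $Y$ have the same initial phases in the register of this digit. If, moreover, $\xi_l=\xi'_l$ whenever $\tau^\circ_l\ne0$, then the shift of this register satisfies $\ip\Delta{\xi-\xi'}\ge sm/K^2$.
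\end{lemma}
\begin{proof}
Let the digit be the $j$th of epoch $e$. The vector $x^{(j-1)}$ is determined by $\omega$, $\rho$, the digits of epoch $e-1$, and the first $j-1$ digits of epoch $e$. This proves the first claim.

Next, we show that the run restricts to a run of this digit's sampler. There is nothing to check for a trivial sampler. Otherwise, its tape is altered only by tampering, in at most $K^{2}\sqrt{m'}$ bits, and by Step 3 for epoch $e+1$ if $e<\Lambda$. The supports of $\tau^{e+1}$ and $\tau^\circ$ have size at most $2K_{e+1}^{B-1}\sqrt{m'}$ each, and the cells of a position occupy at most $K^3$ bits. So Step 3 alters at most $K_{e+1}^B\sqrt{m'}$ bits. The total is at most $K_e\sqrt{m'}$, as required. Soundness of the sampler now yields
\[
\sum_l\tau^e_l\,\gap_l\ge\delta^2d'/4,\qquad\text{where }\gap_l=\tfrac12\|\xi_l-\xi_l'\|^2 .
\]
We have $\|\Theta_j-\xi\|_\infty\le q/(Q-1)\le\frac14$. Since $\xi_l-\xi'_l$ is integral,
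\[
\ip{(\Theta_j)_l}{\xi_l-\xi'_l}\ge\gap_l-\tfrac14\|\xi_l-\xi_l'\|_1\ge\tfrac12\gap_l .
\]
By assumption, $\tau^\circ$ contributes nothing to $\ip\Delta{\xi-\xi'}$. So this inner product is at least $s\delta^2d'/8\ge sm/K^2$.
\end{proof}

\subsection{Construction of the Sampler}

Define $N_0=K^{100}$, $N_i=N_{i-1}^{100}$ and $M_i=\mu/N_i^{30}$. Let $h$ be maximal with $N_h^{30}\le F$. Since $N_1^{30}=K^B$, we have $h\ge1$. For $i\le h$, the number $M_i$ is a power of two dividing $F^7$, so buckets of $M_i$ positions never straddle encoded rows.

The sampler is shown in Figure~\ref{fig:sampler}. Its stack ensures that $X$ and $Y$ differ on a random set $C$ of columns. These columns form a shorter message, the \emph{token}, which we can afford to store in the balanced encoding. The links then transfer the guarantee for the token to the encoding $\theta$. Link $i$ is cheap because it only stores a $K^{-i}$ fraction of the rows.

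\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
\begin{enumerate}
\item \textbf{Columns.} Cut $[F]$ into $N_0$ equal intervals and weight them by an $(N_0,K)$-pick. This gives $W^\circ\in\{0,K\}^F$, with support $C$ of size $F/K$. Let $\sigma^\circ$ be a $(d',M_0)$-pick. Run the stack in inner mode with $\tau^\circ=W^\circ\sigma^\circ$. Its tape is the tape of the sampler, and all other memory is scratch.
\item \textbf{Token.} For each value of the first index, the columns of $X$ in $C$ have $Fw/K$ entries. Pad them with zeros and arrange them as a $k\times(2w/K)$ array. This defines a message $\tilde X$ of width $2w/K$. Let $\tilde\theta$ be its balanced encoding, with $\tilde d$ positions. Apply a $(2w/K,K_\Lambda,\tilde\theta)$-sampler to $\tilde X$, with output $\tilde\tau$.
\item \textbf{Rows.} Let $W_0\equiv1$. For $1\le i\le h$, cut $[F]$ into $N_i$ equal intervals, and obtain $W_i$ by multiplying $W_{i-1}$ by an $(N_i,K)$-pick on these intervals.
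\item \textbf{Samples.} Let $\Theta$ be the concatenation of $\theta(X)$ and $\tilde\theta(\tilde X)$, with $d^*=d+\tilde d$ positions. For $1\le i\le h$, let $\sigma_i$ be a $(d^*,M_i)$-pick and let $\tau_i=W_i\sigma_i$. Let $\tau_{h+1}=W_h$.
\item \textbf{Links.} Link $0$ has order $N_0$ and modulus $P$. It goes from $\tilde\tau$ to $\tau_1$ and carries $\tilde\theta(\tilde X)$. For $1\le i\le h$, link $i$ has order $N_i$ and modulus $N_{i+1}^{210}$. It goes from $\tau_{i+1}$ to $\tau_i$ and carries $\Theta$, and it stores only the positions with $W_i\ne0$, in increasing order. The phases of each link are kept in scratch cells of their own, to which the shift is added.
\item \textbf{Tests.} The test vector of a message $Y$ for link $0$ is $\tilde\theta(\tilde Y)$. For link $i\ge1$, it has two test vectors, $(\theta(Y),0)$ and $(0,\tilde\theta(\tilde Y))$, restricted to the stored positions. The left test requires that $Y$ and $\tilde Y$ pass the left tests of Steps 1 and 2, and that all test vectors are typical. The right test requires the same with the right tests, \emph{for every possible value of} $C,W_1,\dots,W_h$.
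\item \textbf{Output.} Output $\tau_1$ restricted to the positions of $\theta$. The picks of Steps 3 and 4 are the public coins. All other coins are private.
\end{enumerate}
\end{minipage}}
\caption{The $(w,K,\theta)$-sampler. All picks are independent. A weight on $[F]$ is applied to every position of the corresponding encoded row.\label{fig:sampler}}
\end{figure}

We check that this is well defined. We have $m/K\le\tilde d\le8m/K^{0.8}$ and $d^*D\le Km$. The weight $W_i$ equals $K^i$ on exactly $F/K^i$ rows and vanishes elsewhere, so the size of link $i$ does not depend on the coins. All weights have average $1$ on each of the two parts of $\Theta$. The nonzero value of the output is $KM_1=\mu K^{1-B}$.

Finally, multiply a nonzero weight of link $i$ by $s_i=N_i^8/\mu$. The result is a power of two that is at most $N_i^{-6}$ and at least the reciprocal of the modulus. For $i=h$, the latter uses $\mu\le F^7<N_{h+1}^{210}$. So all shifts are as required in Section~\ref{sec:reg}.

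\subsection{Analysis of the Sampler}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
We verify the four properties in turn.

\subparagraph*{\emph{Size.}}
The samplers of the digits contribute at most $5000m/\log K_\Lambda$. The sampler of the token contributes at most $6m/K$, including its tape. The cells of epoch $1$ contribute at most $2m/\Lambda\le4000m/\log K$. The digit registers contribute $2Kd'D'\le4m/b\le50m/\log K$. The links contribute at most
\[
\tilde d(\log P+2)+2K^{0.1}m\sum_{i\ge1}K^{-i}\big(210\cdot100^{i+2}\log K+2\big)\le m/\sqrt K .
\]
There are $2h+2\le F$ picks, and each uses at most $m/F^2$ coins, since $M_i\ge F^4$. The total is at most $5000m/\log K$.

\subparagraph*{\emph{Completeness.}}
For fixed coins and uniform $\omega$, the initial phases of each new register are uniform. By Lemma~\ref{lem:typ} and induction, tameness or the left test fails with probability at most
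\[
\frac{K+1}{K_\Lambda}+K\Big(\frac{24}{K^3}+2^{-K^2}\Big)+\sum_{i=0}^h\Big(\frac{24}{N_i^3}+2^{1-N_i^2}\Big)\le\frac1K .
\]
For uniform $\omega'$, the final phases of each new register are uniform, and so is the memory of each smaller sampler. The set $C$ takes at most $2^{N_0}$ values. The test vectors of link $i$ depend only on the message and on $C,W_1,\dots,W_i$, which take at most $2^{2N_i}$ values. So the right test fails with probability at most
\[
K2^{-K_\Lambda}+K2^{-K^2}+2^{N_0-K_\Lambda}+\sum_{i=0}^h2^{1+2N_i-N_i^2}\le2^{-K}.
\]

\subparagraph*{\emph{Hiding.}}
Take at most $K$ copies and a load. We average over the coins in three phases.

\emph{Phase 1.} In each copy, we average over the coins of the token's sampler. Its output occurs only in link $0$, which is a valid load for it, since $\tilde ds_0^2\le K_\Lambda$ and $N_0^{10}\le K_\Lambda$. With error $1/K_\Lambda$ per copy, the shift of this sampler becomes $0$ and $\tilde\tau$ is replaced by $1$.

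\emph{Phase 2.} We treat $i=h,h-1,\dots,1$ in turn. At the start of round $i$, the links above $i$ have shift $0$, and link $i$ has shift $s_i(W_i-\tau_i)\Theta$.

We first average over $\sigma_i$. It occurs only in links $i$ and $i-1$ of the copies, and in the load if $i=1$. The joint shift is affine in $\sigma_i$, and different positions affect disjoint coordinates. Lemma~\ref{lem:hide} applies with $G=d^*\ge m/K$, $L=M_i$, $\varepsilon=N_i^{-10}$ and $a=N_i^{17}$, because
\[
d^*\big(2K\cdot s_i^2K^{2i}\cdot DK^2+K^3/d\big)\le N_i^{17}.
\]
It gives $\zeta\le N_i^{27-30}\sqrt K\le N_i^{-2}$. This replaces $\tau_i$ by $W_i$. Link $i$ now has shift $0$, whichever positions it stores.

We then average over the pick that defines $W_i$. It now occurs only in link $i-1$, and in the load if $i=1$. The positions stored in that link do not depend on this pick. Lemma~\ref{lem:hide} applies with $G=N_i$, $L=K$, $\varepsilon=N_{i-1}^{-10}$ and $a=N_{i-1}^{17}$, because
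\[
K\cdot s_{i-1}^2K^{2i-2}\cdot d^*DK^2+K\le N_{i-1}^{17}.
\]
It gives $\zeta=KN_{i-1}^{27-50}\le N_{i-1}^{-2}$. This replaces $W_i$ by $W_{i-1}$ and completes round $i$. After round $1$, all links and the load have shift $0$. In particular, the shift no longer depends on the tokens.

\emph{Phase 3.} Only the stacks remain, and we treat each copy separately. For each epoch $e$, the digit registers are a valid load for the $R\le K_e$ samplers of that epoch. With total error $\Lambda/K_\Lambda$, the shifts of all these samplers become $0$, and each $\tau^e$ in \eqref{eq:stack} is replaced by $1$.

We now apply Lemma~\ref{lem:hide} to $\sigma^\circ$ and then to the pick that defines $W^\circ$, both times with $a=4K^{21}$ and $\varepsilon=K^{-10}$. Since $d'\ge m/K^2$, we obtain $\zeta\le4K^{32}/N_0^{30}$ and $\zeta=4K^{32}/K^{50}$, respectively. This replaces $\tau^\circ$ by $1$, so the whole shift is $0$.

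The errors of the three phases, summed over all copies, total less than $1/K$.

\subparagraph*{\emph{Soundness.}}
Suppose that a run of $X$ accepts $X$ and $Y\ne X$. We first claim that $\tilde X\ne\tilde Y$. Otherwise, $X$ and $Y$ agree on the columns in $C$, so their encoded digits agree on the support of $\tau^\circ$. Consider the register of the first differing digit. Lemma~\ref{lem:stack} gives $\ip\Delta{\xi-\xi'}\ge sm/K^2$. It also shows that both left tests use the same lift on this register. Hence Lemma~\ref{lem:link} bounds the same quantity by $sm/K^3$, a contradiction.

The token's sampler lies in scratch memory and is not tampered with. Write $\tilde A(\tau)$ for the $\tau$-weighted average gap between $\tilde\theta(\tilde X)$ and $\tilde\theta(\tilde Y)$, and define $A(\tau)$ likewise for $\theta(X)$ and $\theta(Y)$. By induction,
\[
\tilde A(\tilde\tau)\ge(\delta-K_\Lambda^{-0.05})(1-1/q).
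\]
The links are undamaged, and their initial phases do not depend on the message. Since $d,\tilde d\ge m/K$, Lemma~\ref{lem:link} shows that $\tilde A$ differs by at most $K/N_i^3$ between the two weights of link $i$. For $i\ge1$, the same holds for $A$. Summing over the links gives
\[
|\tilde A(\tilde\tau)-\tilde A(W_h)|\le K^{-2}\qquad\text{and}\qquad|A(\tau_1)-A(W_h)|\le K^{-2}.
\]
Let $p=\frac1F\sum_aW_h(a)$, where the sum is over the rows $a$ in which $\tilde X$ and $\tilde Y$ differ. As $\tilde\theta$ is balanced, $(1+1/q)p\ge\tilde A(W_h)\ge\delta-2/q$. Hence $p\ge\delta-3/q$.

Encoding along the first index commutes with encoding along the second. So, given $C$, row $a$ of $\tilde X$ is a function of row $a$ of $X$. Thus $X$ and $Y$ differ in all rows counted by $p$, and
\[
A(\tau_1)\ge\gamma p-K^{-2}\ge\gamma(\delta-3/q-1/K)\ge\gamma(\delta-K^{-0.05}).\qedhere
\]
\end{proof}

\section{Dense Ruzsa--Szemer\'edi Graphs}\label{sec:graph}

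\subsection{The Graph}

We now use the stack in outer mode, with a constant number of digits. Its shift no longer has mean zero, but it is small enough to remain hidden.

\begin{mainthm}
For every $\eta\in(0,1)$, there is a constant $c\ge2^{-2^{O(1/\eta)}}$ such that, for all sufficiently large $n$, there is a bipartite $n$-vertex $(r,t)$-RS graph with $r\ge cn$ and $t\ge n^{1-\eta}$.
\end{mainthm}

\begin{proof}
Let $\delta$ be the largest power of two with $\delta\le\eta/32$. Let $K=K_{\min}$ and $Z=\lfloor n/4\rfloor$. Choose $F$ and a multiple $w$ of $F^9$ in $[F^{10},F^{11}]$ such that
\[
\frac{\log n}{1+10\delta}\le m\le\frac{\log Z}{1+9\delta}.
\]
This is possible for large $n$. Indeed, for fixed $F$, consecutive values of $m$ have ratio at most $1+1/F$, and the ranges for $F$ and $2F$ overlap.

Take the stack for $(w,K)$ in outer mode. By the size estimate in the proof of Lemma~\ref{lem:sampler}, its overhead is at most $5000m/\log K\le\delta m$.

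\subparagraph*{\emph{Vertices.}}
Give each register with $g$ coordinates a \emph{seed} of $2g$ bits. For each phase vector, fix a map from seeds to lifts under which a uniform seed is within distance $2^{-g}$ of a standard lift. Such a map is obtained by rounding the $2^g$ probabilities.

Let $U$ be the set of triples consisting of a memory state $\omega$, coins $\rho$, and a seed for each register. For $u\in U$ and a message $X$, let $z^X(u)$ be the lift of $\alpha(\omega,\rho,X)$ given by the seeds. Two messages with the same initial phases on a register then have the same lift there.

Let $V$ be the set of pairs $(\omega',z')$, where $z'$ is a lift of $\alpha'(\omega')$. Let $\nu$ be the distribution on $V$ with $\omega'$ uniform and $z'$ standard. We have $|U|,|V|\le2^{(1+9\delta)m}\le Z$.

\subparagraph*{\emph{Edges.}}
Each message $X$ defines a random pair $(u,v)$. Choose $u$ uniformly and put $\omega'=\pi_{X,\rho}(\omega)$. Let $z'$ follow $z^X(u)$, with its damaged coordinates drawn as in $\mathcal L_\Delta$, and let $v=(\omega',z')$.

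We claim that $v$ is within distance $2/K$ of $\nu$. There are at most $m$ registers, so up to an error $m2^{-F}$ we may assume that $z^X(u)$ is standard. Then $z'$ has distribution $\mathcal L_{\Delta(\rho,X)}$ given $\omega'$ and $\rho$. Since $\pi_{X,\rho}$ is a permutation, $\omega'$ is uniform and independent of $\rho$. We may therefore fix $\omega'$ and average over $\rho$.

As in Phase 3 above, the hiding property replaces the shifts of the samplers by $0$ and each $\tau^e$ by $1$, with error $\Lambda/K_\Lambda$. The remaining shift $\bar\Delta$ lies on the digit registers and satisfies $\|\bar\Delta\|^2\le s^2K^2m\le4K^{-14}$. By \eqref{eq:chi} in Appendix~\ref{app}, the $\chi^2$-divergence of $\mathcal L_{\bar\Delta}$ from $\mathcal L_0$ is at most $\exp(40K^{-4})-1$. The claim follows.

Call $(u,v)$ \emph{good} if it is a run that accepts $X$ and if every digit register has at most $K^{-13}\mu$ overflows. A digit register has $\|\Delta\|_1\le sm\le4K^{-8}\mu$, so Lemma~\ref{lem:typ} bounds its expected number of overflows by $12K^{-18}\mu$. Together with the claim, Lemma~\ref{lem:typ} and the completeness of the samplers, this shows that $(u,v)$ is good with probability at least $\frac34$.

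Multiply the probability of each pair $(u,v)$ by $\min\{1,\nu(v)/\Pr[v]\}$, and discard the pairs that are not good. This leaves a measure $\Pi_X$ of mass at least $\frac12$. Its marginals are bounded by the uniform distribution on $U$ and by $\nu$.

\subparagraph*{\emph{Signatures.}}
Cut $[-K^3\mu,K^3\mu]$ into $2K^{14}$ intervals of length $K^{-11}\mu$. For each encoded digit $\xi$ of $X$, record the intervals that contain $\ip{z^X(u)}\xi$ and $\ip{z'}\xi$, where both products are taken on the register of that digit. These $2K$ intervals form the \emph{signature} of a good pair. There are $S=(2K^{14})^{2K}$ signatures.

Every $\Pi_X$ gives mass at least $1/(2S)$ to some signature. So one signature has this property for a set $\mathcal X$ of at least $2^{(1-2\delta)m}/S\ge n^{1-\eta}$ messages. For $X\in\mathcal X$, restrict $\Pi_X$ to this signature.

Let $U_X\subseteq U$ and $V_X\subseteq V$ be the projections of the support of $\Pi_X$. We claim that no pair $(u,v)$ in the support of $\Pi_X$ lies in $U_Y\times V_Y$ for another $Y\in\mathcal X$.

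Suppose otherwise. The left test of $Y$ and the first half of its signature depend only on $u$, while the right test and the second half depend only on $v$. So the run $(u,v)$ accepts $Y$, and $X$ and $Y$ give it the same signature. Consider the register of their first differing digit. It is undamaged, and by Lemma~\ref{lem:stack} both messages have the same lift on it. Inequality~\eqref{eq:follow} gives
\[
\ip\Delta{\xi-\xi'}\le2K^{-11}\mu+4K^{-12}\mu<K^{-10}\mu\le sm/K^2,
\]
which contradicts Lemma~\ref{lem:stack}.

\subparagraph*{\emph{Matchings.}}
Replace each $u\in U$ by $\lceil Z/|U|\rceil$ copies and each $v\in V$ by $\lceil Z\nu(v)\rceil$ copies. This gives at most $4Z\le n$ vertices, and we add isolated vertices to reach $n$.

For $X\in\mathcal X$, spread the weight $Z\,\Pi_X(u,v)$ evenly over the pairs of copies of $u$ and $v$. The result is a fractional bipartite matching of value at least $Z/(2S)$. Its support therefore contains a matching $\mathcal M_X$ of size $r=\lceil Z/(2S)\rceil$.

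By the claim, no edge of $\mathcal M_X$ has both endpoints covered by another matching $\mathcal M_Y$. So the matchings are disjoint, and each is induced in their union. We may take $c=1/(9S)\ge2^{-K^2}$.
\end{proof}

\subsection{Streaming Lower Bound}

For completeness, we include the reduction of Goel et al.\ \cite{GKK12} for our parameters.

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Take the graph of Theorem~\ref{thm:main} on $n_0=\lfloor n/2\rfloor$ vertices, with matchings $\mathcal M_1,\dots,\mathcal M_t$, and let $\epsilon=c/12$. The stream starts with a uniformly random subset $H$ of its edges. Then, for a uniform $i\in[t]$, it attaches a pendant edge to each of the $n_0-2r$ vertices not covered by $\mathcal M_i$.

The maximum matching has size at least $n_0-2r+|H\cap \mathcal M_i|$ and at most $n_0$. Since $\mathcal M_i$ is induced, any matching has at most $n_0-2r$ edges outside $\mathcal M_i$. With probability $1-o(1)$ we have $|H\cap \mathcal M_i|\ge r/3$, and then a correct output contains at least $r/4$ edges of $\mathcal M_i$.

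Fix the algorithm's randomness so that, with probability at least $\frac12$, its output is correct and contains $r/4$ edges of $\mathcal M_i$. For at least a third of all $H$, this happens for at least $t/4$ indices $i$.

The memory state after $H$ determines the outputs for all $i$. Given this state and the set of successful indices, at least $rt/16$ specified edges must lie in $H$. An algorithm with $g$ bits of memory therefore satisfies $2^{g}\cdot2^t\cdot2^{-rt/16}\ge\frac13$. Hence $g=\Omega(rt)=\Omega(n^{2-\eta})$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that RS graphs with linear-size induced matchings can have $n^{2-\eta}$ edges, for any $\eta>0$. Consequently, no fixed polynomial saving over storing the whole graph is possible for one-pass matching algorithms at all constant accuracies.

Two questions remain. First, our constant $c$ depends on $\eta$. Is there a single $c>0$ that allows $n^{1-o(1)}$ induced matchings of size $cn$? Second, if there is not, what is the true trade-off? Our construction gives the exponent $1-O(1/\log\log(1/c))$, and no upper bound of the form $n^{1-\Omega(1)}$ is known for any $c<\frac14$.

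\appendix
\section{Proof of Lemma~\ref{lem:hide}}\label{app}

Fix the phases and the vector $c$. For each coordinate $i$, single out one of its two lifts, and let $p_i(x)$ be the probability of this lift under the shift $c_i+x$. Then
\[
|p_i'|\le\pi/2,\qquad|p_i''|\le\pi^2/2,\qquad p_i(1-p_i)\ge\varepsilon/4 .
\]
Define
\[
H(\Delta)_i=\frac{p_i(\Delta_i)-p_i(0)}{\sqrt{p_i(0)(1-p_i(0))}},\qquad\text{so that}\quad H(\Delta)_i^2\le\frac{10\Delta_i^2}\varepsilon .
\]
Let $\Delta'$ be an independent copy of a random vector $\Delta$. Expanding the square of the likelihood ratio gives
\begin{equation}\label{eq:chi}
1+\chi^2\big(\E\,\mathcal L_{c+\Delta}\,\big\|\,\mathcal L_c\big)=\E\prod_i\big(1+H(\Delta)_iH(\Delta')_i\big)\le\E\exp\ip{H(\Delta)}{H(\Delta')} .
\end{equation}
Each factor is nonnegative, since it is the expectation of a product of two likelihood ratios. For a fixed $\Delta$, the right-hand side is at most $\exp(10\|\Delta\|^2/\varepsilon)$.

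We may assume that $\zeta\le1/100$. Put $x=10a/(\varepsilon G)$, so that $3L^2x\le30\zeta^2\le1$. Different buckets are independent and act on disjoint coordinates, so we first consider a single bucket. If index $g$ is chosen, its shift is $\Delta^g=Ly_g-\sum_{g'}y_{g'}$, where the sum is over the bucket.

Let $g$ and $g'$ be independent uniform indices of the bucket, and let $T=\ip{H(\Delta^g)}{H(\Delta^{g'})}$. The supports of the vectors $y_g$ are disjoint. Hence $|T|\le L^2x$ if $g=g'$, and $|T|\le3Lx$ otherwise. It follows that $|T|\le1$ and
\[
\E\,T^2\le L^3x^2+9L^2x^2\le10L^3x^2 .
\]
For a coordinate $i$ in the support of $y_j$, the entry $\Delta^g_i$ has mean $0$ and second moment at most $L(y_j)_i^2$. Taylor's theorem gives $|\E\,H(\Delta^g)_i|\le5L(y_j)_i^2/\sqrt\varepsilon$. Therefore
\[
\E\,T=\|\E\,H(\Delta^g)\|^2\le\frac{25L^3a^2}{\varepsilon G^2}\le L^3x^2 .
\]
Since $e^T\le1+T+T^2$ for $|T|\le1$, we obtain $\E\,e^T\le1+11L^3x^2$. Multiplying over the $G/L$ buckets yields
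\[
1+\chi^2\le\exp(11GL^2x^2)=\exp(1100\zeta^2)\le1+2200\zeta^2 .
\]
The total variation distance is at most $\frac12\sqrt{\chi^2}\le100\zeta$. \qed

\end{document}
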